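# On analytic discs in rationally connected varieties over non-archimedean fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Runge approximation theorem for maps from discs to a smooth projective rationally connected variety over a complete non-archimedean field. The field need not be algebraically closed, and the variety may have arbitrarily bad reduction. The residue characteristic is required to be zero, or large in terms of the degree of the variety and the dimension of its ambient space. A key step is that all rational points on an analytic disc are $R$-equivalent. In particular, over a discretely valued field, the $R$-equivalence class of a point depends only on its reduction in any smooth model. For every prime $p$ we give an example over $\mathbb Q_p$ showing that a restriction on the residue characteristic is necessary.

**Contents**

§0. Introduction/Main Results
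§1. Background
§2. Patching of analytic maps along circles
§3. Analytic discs and rational curves

## §0. Introduction/Main Results

Runge's theorem allows one to approximate analytic functions on finitely many disjoint closed discs by a single rational function. The problem of replacing the target $\mathbb P^1$ by a rationally connected variety has been much studied over $\mathbb C$ and $\mathbb R$ (cf. [Gournay], [Benoist-Wittenberg], [Alarcón-Forstnerič], and the recent preprints [Du-Guo-Xie], [Wu]). This paper treats the non-archimedean problem, together with the related problem of controlling $R$-equivalence on varieties with bad reduction.

Let $K$ be a field which is complete for a non-trivial non-archimedean absolute value, with residue field $k$ of characteristic $p\ge 0$. Let $X\subset \mathbb P^N_K$ be a smooth, projective, geometrically integral and separably rationally connected variety. For a field $L\supset K$, two points of $X(L)$ are *$R$-equivalent* if they are joined by a chain of $L$-morphisms $\mathbb P^1_L\to X_L$, with consecutive links meeting at the images of $L$-points. We work under the following tameness condition.

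**(T)** *For every field $L\supset K$, any two points of $X(L)$ become $R$-equivalent over some finite extension of $L$ of degree prime to $p$.*

When $p=0$ the restriction on the degree is void. Condition (T) does not involve a model of $X$, and it holds in each of the following cases (cf. Lemma 1.1.2).

(a) $p=0$.

(b) $\operatorname{char}K=0$ and $p$ exceeds a constant depending only on $N$ and $\deg X$.

(c) $X$ is a hypersurface of degree $d<p$ and $N\ge 2d-1$.

Our first main result is the approximation theorem (cf. Theorem 3.2).

**Theorem 1.** *Assume (T). Let $D_1,\dots,D_\ell$ be pairwise disjoint closed discs in the affine line with centres $\alpha_i\in K$, and let $\varphi_i:D_i\to X^{\rm an}$ be $K$-analytic morphisms. The following are equivalent.*

*(i) The points $\varphi_i(\alpha_i)\in X(K)$ lie in a single $R$-equivalence class.*

*(ii) For all $\varepsilon>0$ and $m\ge1$ there is a $K$-morphism $h:\mathbb P^1_K\to X$ which, for every $i$, is within $\varepsilon$ of $\varphi_i$ on the whole of $D_i$ and agrees with $\varphi_i$ modulo $(z-\alpha_i)^m$.*

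Condition (i) is automatic if $\ell=1$ or if $K$ is algebraically closed. Thus every analytic disc in $X$ is a uniform limit of rational curves defined over $K$. We deduce Theorem 1 from the following (cf. Theorem 3.1).

**Theorem 2.** *Assume (T). Two points of $X(K)$ are $R$-equivalent if and only if they are the images of two $K$-points under a $K$-analytic morphism from the closed unit disc to $X^{\rm an}$.*

These theorems have the following consequence for models (cf. Theorem 3.3).

**Theorem 3.** *Assume (T) and that $K$ is discretely valued. Let $\mathcal X$ be a smooth separated $\mathcal O_K$-scheme of finite type, not necessarily proper, with generic fibre $X$.*

*(i) Every morphism $\mathbb A^1_k\to\mathcal X_k$ is the reduction of a morphism $\mathbb P^1_K\to X$, restricted to the closed unit disc.*

*(ii) Two points of $\mathcal X(\mathcal O_K)$ are $R$-equivalent if their reductions are equal, or are joined by a chain of morphisms $\mathbb A^1_k\to \mathcal X_k$.*

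*In particular, if $\mathcal X$ is a weak Néron model then $X(K)/R$ is a quotient of $\mathcal X_k(k)$.*

The closest earlier results known to us are due to Kollár. He proved that $R$-equivalence classes are open ([Kollár1]). This gives Theorem 2 only after shrinking the disc by an amount which is not controlled. He also proved that if $X$ has a smooth *projective* model with *separably rationally connected* special fibre, then reduction is bijective on $R$-equivalence classes ([Kollár2], Theorem 2). That theorem needs no bound on $p$, but its proof smooths combs made of very free curves in the special fibre. Under bad reduction a component of $\mathcal X_k$ need not contain any such curve, and $X(K)/R$ can be infinite (cf. the examples in loc. cit.). Theorem 3 requires nothing of the special fibre.

To prove Theorem 2 we compose the given disc with a rational function whose poles form one Galois orbit, and remove small discs around the poles. The function is chosen so that the resulting map can be continued across each hole, after a small perturbation. Attaching rational curves at conjugate points is an idea from [Kollár1]. The gluing is a Cartan-type splitting argument, as in the patching method of [Harbater-Hartmann-Krashen], and takes place at points of type 3, as in [Mehmeti].

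Theorems 1 and 2 fail without (T) over every $\mathbb Q_p$ (cf. Example 3.4). We do not know whether Theorem 1 needs (T) when $K$ is algebraically closed. We also do not treat approximation on affinoids other than unions of discs.

In §1 we gather preliminary material. In §2 we prove the patching result, Proposition 2.2. In §3 we prove Theorems 1, 2 and 3.

### Notations

Analytic spaces are taken in the sense of [Berkovich], and affinoids need not be strict. If $W$ is an affinoid and $Y$ is a quasi-projective scheme, we identify morphisms $W\to Y^{\rm an}$ with points of $Y(\mathcal O(W))$. The distance between two morphisms $W\to X^{\rm an}$ is the supremum, over $w\in W$, of the chordal distance between the induced points of $\mathbb P^N(\mathcal H(w))$. We put $n=\dim X$.

We write $D_K(r)$ for the disc $|z|\le r$ and $A_K(a,b)$ for the annulus $a\le |z|\le b$. We put
$$K_r=\mathcal O(A_K(r,r))=\Big\{\sum_{j\in\mathbb Z}c_jz^j\ :\ |c_j|r^j\to0 \text{ as } |j|\to\infty\Big\}.$$
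We call $r>0$ *irrational* if no power $r^j$ with $j\ge1$ lies in $|K^\times|$. In that case $K_r$ is a complete valued field with residue field $k$ and value group $|K^\times|\,r^{\mathbb Z}$.

## §1. Background

### 1.1. Rational curves

Let $M\subset\operatorname{Hom}(\mathbb P^1,X)$ be the open subscheme of very free morphisms, that is, those $\gamma$ for which $\gamma^*T_X$ is ample. The morphism
$$\operatorname{ev}:M\to X\times X,\qquad \gamma\mapsto(\gamma(\infty),\gamma(0)),$$
is smooth and surjective (cf. [Kollár], II.3 and IV.3.9).

**Proposition 1.1.1 (Kollár).** *Let $L\supset K$ be a complete valued field. If $x,y\in X(L)$ are $R$-equivalent, then $(x,y)\in \operatorname{ev}(M(L))$. The $R$-equivalence classes are open in $X(L)$.*

*Proof.* The field $L$ is large, so by [Kollár2], Theorem 23, the points $x,y$ are images of $L$-points under one very free morphism. Composing with a suitable finite self-map of $\mathbb P^1_L$ moves these two points to $\infty$ and $0$. The second assertion follows because a smooth morphism is open on $L$-points. ∎

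**Lemma 1.1.2.** *Condition (T) holds in the cases (a), (b), (c) of §0. If (T) holds, then it holds, with the same $p$, for a model of $X$ over some finitely generated subfield of $K$.*

*Proof.* Case (a) follows from the surjectivity of $\operatorname{ev}$.

For (b), consider triples $(X',x,y)$, where $X'\subset\mathbb P^N$ is smooth and rationally connected of the given degree and $x,y\in X'$. They are parametrised by a scheme $H$ of finite type over $\mathbb Q$, since only finitely many Hilbert polynomials occur and rational connectedness is an open condition ([Kollár], IV.3.11). At the generic point of any integral subscheme of $H$, the two marked points lie on a rational curve over some finite extension. Spread this out and apply noetherian induction. We obtain a finite partition of $H$ into locally closed subschemes, and finite locally free coverings of them over which the marked points are joined by a rational curve. It suffices to take $p$ larger than the degrees of these coverings.

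For (c), let $F$ be the equation of $X$ and let $x,y\in X(L)$. Require $F(\lambda x+\mu z)$ and $F(\lambda y+\mu z)$ to vanish identically in $\lambda,\mu$. This imposes $2d-1\le N$ equations on $z\in\mathbb P^N$, of degrees between $1$ and $d$. Their zero locus carries a zero-cycle whose degree is the product of these degrees ([Fulton], 14.1). It therefore has a closed point of degree prime to $p$. Over the residue field of this point, $x$ and $y$ are joined by at most two lines.

Finally, assume (T). The noetherian induction above, applied to $X\times X$, gives finitely many strata with finite locally free coverings of degree prime to $p$, over which the two tautological points are joined by a chain of rational curves. Conversely, such data imply (T), because each fibre of such a covering has a point of degree prime to $p$. These data are defined over a finitely generated field. ∎

### 1.2. Tubes and overconvergence

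Let $B$ be an affinoid algebra. For a finite set of variables $T$, write $B\{T\}$ for the ring of power series over $B$ which converge on some polydisc of positive radius. By the implicit function theorem, $B\{T\}$ is henselian along $(T)$. Thus a $B$-point of an affine étale $B\{T\}$-scheme lifts uniquely to a $B\{T\}$-point.

**Definition/Lemma 1.2.1 (Tubes).** *Let $f\in X(B)$ and $T=(T_1,\dots,T_n)$. A* tube *around $f$ is a point $s\in X(B\{T\})$ with $s(0)=f$ for which there exist an affine open $U\subset X_B$ containing the section $f$ and an étale morphism $t:U\to\mathbb A^n_B$ with $t(s)=T$.*

*(i) Tubes pull back along morphisms of affinoids.*

*(ii) If $s$ is a tube, every $s'\in X(B\{S\})$ with $s'(0)=f$ satisfies $s'=s(t(s'))$.*

*(iii) If $B$ is a principal ideal domain, for instance the algebra of a closed disc, then every $f\in X(B)$ has a tube.*

*Proof.* Assertion (i) is clear. In (ii), the point $s'$ factors through $U$ because $(S)$ lies in the Jacobson radical. Both sides are lifts of $t(s')$ along $t$ which reduce to $f$, so they are equal.

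For (iii), write $f=[f_0:\dots:f_N]$ with $\sum l_jf_j=1$. The complement in $X_B$ of the hyperplane $\sum l_jx_j=0$ is affine and contains the section. Let $I$ be the ideal of the section. The module $I/I^2$ is free, and lifts of a basis define a morphism $t$ to $\mathbb A^n_B$ which is étale along the section. After inverting an element of $1+I$ it is étale. Now lift the point $T$ along $t$. ∎

For a closed disc or annulus $W$, write $\mathcal O(W)^\dagger$ for the union of the rings $\mathcal O(W')$, where $W'$ runs over the discs, resp. annuli, which are strictly larger than $W$ at each end. If $r$ is irrational then $\mathcal O(A_K(r,r))^\dagger$ is a field. The next lemma is a standard form of the approximation theorem of [Elkik].

**Lemma 1.2.2.** *Let $Y$ be a smooth affine $\mathcal O(W)^\dagger$-scheme. Then $Y(\mathcal O(W)^\dagger)$ is dense in $Y(\mathcal O(W))$. Moreover, given $m\ge1$, a morphism $D_K(r)\to X^{\rm an}$ is a uniform limit of morphisms which extend to larger discs and agree with it modulo $z^m$.*

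*Proof.* Embed $Y$ in an affine space and split the normal sequence. The normal bundle then maps to the affine space. The étale locus of this map is an affine open which contains $Y$ and retracts onto $Y$. We may thus assume that $Y$ is étale over an affine space. It is then defined by equations $F(y,w)=0$ whose Jacobian matrix $\partial F/\partial w$ is square and invertible on $Y$.

Truncate the Laurent expansions of a point $(y,w)\in Y(\mathcal O(W))$ to obtain $(y_0,w_0)$. On $W$, the vector $F(y_0,w_0)$ is as small as we wish, while the inverse Jacobian remains bounded. By continuity of the Gauss norms in the radius, the same holds on a slightly larger $W'$. Newton's method in $\mathcal O(W')$ corrects $w_0$ to a solution. If $W$ is a disc and the truncation is long enough, then $F(y_0,w_0)$ and all the corrections are divisible by $z^m$.

For the last assertion, apply this to the smooth affine variety of pairs $(x,l)$, where $x$ lies in the affine cone over $X$ and $\sum l_jx_j=1$. Every morphism from a disc to $X^{\rm an}$ lifts to this variety. ∎

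### 1.3. Tame extensions

A finite extension of degree prime to $p$ of a complete valued field is tamely ramified, and so is its Galois closure.

**Lemma 1.3.1.** *Let $r$ be irrational. Every finite tame extension of $K_r$ embeds over $K_r$ into $K'_{r^{1/e}}$ for some finite tame extension $K'/K$ and some $e$ prime to $p$. Here $K_r\to K'_{r^{1/e}}$ sends $z$ to $z^e$.*

*Proof.* The union of these finite extensions of $K_r$ is henselian. Its residue field is separably closed, and its value group is divisible by every prime other than $p$. Hence it has no non-trivial tame extension. ∎

**Lemma 1.3.2.** *Let $0<\theta<1$. Every finite tame extension of $K$ is contained in a finite Galois extension $K'=K(\alpha)$ with $\alpha\ne0$ and*
$$|\sigma\alpha-\alpha|\ge\theta|\alpha|\qquad\text{for all }\sigma\in\operatorname{Gal}(K'/K),\ \sigma\neq1.$$

*Proof.* Start with a tame Galois extension $K'$ containing the given one. We may assume $K'\ne K$. It suffices to find $\alpha\neq 0$ satisfying the inequalities, since they force $K'=K(\alpha)$.

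Suppose that $|K^\times|$ is dense. As the wild inertia group is trivial, for each $\sigma\ne1$ there is $\beta_\sigma\in K'^\times$ with $|\sigma\beta_\sigma-\beta_\sigma|=|\beta_\sigma|$. Multiply the $\beta_\sigma$ successively by elements of $K^\times$ so that $\theta\le|\beta_\sigma|\le1$ and so that, for each $\tau$, the non-zero numbers among the $|\tau\beta_\sigma-\beta_\sigma|$ are pairwise distinct. At each step only finitely many absolute values are excluded. Then $\alpha=\sum_\sigma\beta_\sigma$ satisfies $|\alpha|\le 1$ and $|\tau\alpha-\alpha|\ge|\beta_\tau|\ge\theta$ for $\tau\neq1$.

Suppose that $|K^\times|$ is discrete. Let $\pi$ be a uniformiser of $K'$, let $k'$ be its residue field, and let $c_\sigma\in k'^\times$ be the residue of $\sigma\pi/\pi$. We seek $b\in k'^\times$ with $c_\sigma\sigma(b)\ne b$ for all $\sigma\ne1$. Then $\pi$ times a lift of $b$ will do.

If $\sigma\ne 1$ lies in the inertia group, then $c_\sigma\ne1$ by tameness, so there is no condition. Otherwise the solutions of $c_\sigma\sigma(b)=b$ form a vector space of dimension at most one over the proper subfield $k'^\sigma$. If $k$ is infinite, these finitely many proper $k$-subspaces do not cover $k'$. If $k$ is finite, their union has at most $[K':K]\,|k'|^{1/2}$ elements. This is less than $|k'|-1$ once $K'$ is replaced by a large enough unramified extension. ∎

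## §2. Patching of analytic maps along circles

In this section we show that two analytic maps can be glued along a circle, after a small perturbation, provided that they are $R$-equivalent on that circle. Condition (T) is not used.

Let $\alpha_1,\dots,\alpha_\ell$, with $\ell\ge1$, be pairwise non-conjugate elements of a separable closure of $K$. Write $K_i=K(\alpha_i)$ and $u_i=z-\alpha_i$, and let $P_i$ be the minimal polynomial of $\alpha_i$. Call a tuple of radii $b=(b_i)$ *admissible* if the closed discs of radius $b_i$ about the conjugates of $\alpha_i$, for $1\le i\le \ell$, are all pairwise disjoint. This is an open condition on $b$.

For admissible $b$, the union of the discs about the conjugates of $\alpha_i$ is defined by $|P_i(z)|\le b_i|P_i'(\alpha_i)|$. Indeed, if $\alpha_i$ is a root of $P_i$ nearest to $z$, then $|P_i(z)|\ge|z-\alpha_i|\,|P_i'(\alpha_i)|$, with equality when $|z-\alpha_i|\le b_i$. By Galois descent, this affinoid domain of $\mathbb P^{1,\rm an}_K$ is the disc $D_{K_i}(b_i)$ with coordinate $u_i$, viewed as a $K$-analytic space. Put
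$$V(b)=\{\,|P_i(z)|\ge b_i|P_i'(\alpha_i)|\ \text{ for all } i\,\}\subset\mathbb P^{1,\rm an}_K .$$
This is an affinoid domain containing $\infty$. It meets $D_{K_i}(b_i)$ in the circle $|u_i|=b_i$, whose algebra we denote by $K_{i,b_i}$.

**Lemma 2.1.** *There is a $K$-linear map $\Theta:\bigoplus_iK_{i,b_i}\to\mathcal O(V(b))$ of norm at most $1$ such that, for every $f=(f_i)$ and every $i$, the function $\Theta(f)-f_i$ on the $i$-th circle extends to $D_{K_i}(b_i)$.*

*Proof.* Write $f_i=\sum_jf_{ij}u_i^j$ and put
$$\Theta(f)=\sum_i\sum_{j<0}\sum_\sigma\sigma(f_{ij})(z-\sigma\alpha_i)^j,$$
where $\sigma$ runs over the $K$-embeddings of $K_i$. Each innermost sum lies in $K(z)$ and has norm at most $|f_{ij}|b_i^j$ on $V(b)$. The terms with a pole at $\alpha_i$ cancel the polar part of $f_i$. The remaining terms converge on $D_{K_i}(b_i)$. ∎

**Proposition 2.2.** *Let $\rho'<\rho<\rho''$ be admissible tuples, the inequalities holding in each coordinate, with all $\rho_i$ irrational. Let $g:V(\rho')\to X^{\rm an}$ be a morphism which has a tube, and let $g_i:D_{K_i}(\rho_i'')\to X^{\rm an}$ be morphisms. Assume that, for each $i$, the two points of $X(K_{i,\rho_i})$ induced by $g$ and $g_i$ are $R$-equivalent.*

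*Then for all $\varepsilon>0$ and $m\ge1$ there is a $K$-morphism $h:\mathbb P^1_K\to X$ which is within $\varepsilon$ of $g$ on $V(\rho'')$, is within $\varepsilon$ of $g_i$ on $D_{K_i}(\rho_i')$, and agrees with $g_i$ modulo $u_i^m$.*

*Proof.* Fix a tube $s$ around $g$ and tubes $s_i$ around the $g_i$.

*Step 1: families of rational curves over annuli.* Let $\kappa_i$ be the field $\mathcal O(A_{K_i}(\rho_i,\rho_i))^\dagger$. The fibre of $\operatorname{ev}$ over $(g,g_i)\in (X\times X)(\kappa_i)$ is smooth, and it has a $K_{i,\rho_i}$-point by Proposition 1.1.1. By Lemma 1.2.2, applied to an affine open, it has a $\kappa_i$-point $\gamma_i$. Choose an affine locally closed subscheme of $M_{\kappa_i}$ through $\gamma_i$ which is étale over $(X\times X)_{\kappa_i}$. These data spread out to
$$B_i=\mathcal O(A_{K_i}(a_i,b_i))\quad\text{for some}\quad\rho_i'<a_i<\rho_i<b_i<\rho_i''.$$
Let $S$ and $T$ be two sets of $n$ variables. By étaleness, $\gamma_i$ lifts to a point $\Gamma_i\in M(B_i\{S,T\})$ with
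$$\Gamma_i(\infty)=s(S),\qquad\Gamma_i(0)=s_i(T).$$

Now expand $\Gamma_i$ near $\infty$ and near $0$. By Lemma 1.2.1(ii) there are $E_i\in B_i\{S,T,\mu\}^n$ and $F_i\in B_i\{S,T,\lambda\}^n$ with
$$\Gamma_i(1/\mu)=s\big(S+\mu E_i(S,T,\mu)\big),\qquad \Gamma_i(\lambda)=s_i\big(T+\lambda F_i(S,T,\lambda)\big).\tag{1}$$
Choose $c>0$ so that $\Gamma_i$, $E_i$, $F_i$ and the identities (1) are defined over the closed polydiscs of radius $c$. On arguments of norm at most $c$, the series $E_i$ and $F_i$ are bounded and Lipschitz.

*Step 2: a fixed point.* Choose an integer $j\ge1$ and $c_i\in K^\times$ with $a_i^j<|c_i|<b_i^j$. For an integer $\nu\ge1$ put
$$\lambda_i=(u_i^j/c_i)^\nu\in B_i^\times.$$
As $\nu\to\infty$, the function $\lambda_i$ tends to $0$ on the inner circle $|u_i|=a_i$, and $\lambda_i^{-1}$ tends to $0$ on the outer circle $|u_i|=b_i$.

Let $\mathcal B$ be the closed ball of radius $c$ in $\bigoplus_i(B_i^n\oplus B_i^n)$. For $\nu$ large and $(v_i,w_i)_i\in\mathcal B$, put
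$$e_i=\lambda_i^{-1}E_i(v_i,w_i,\lambda_i^{-1})\in K_{i,b_i}^n,\qquad f_i=\lambda_iF_i(v_i,w_i,\lambda_i)\in K_{i,a_i}^n .$$
Split $f_i=f_i^{<m}+f_i^{\ge m}$ according to the degree in $u_i$. With $e=(e_i)$, define
$$v_i'=\Theta(e)-e_i,\qquad w_i'=-f_i^{<m}.$$

By Lemma 2.1, $v_i'$ extends to $D_{K_i}(b_i)$. So it lies in $B_i^n$, with norm at most $\|e\|$. The series $w_i'$ has only terms of degree less than $m$. So it also lies in $B_i^n$, with norm at most $(b_i/a_i)^m\|f_i\|$.

Consequently both the supremum and the Lipschitz constant of the map $(v,w)\mapsto(v',w')$ on $\mathcal B$ tend to $0$ as $\nu\to\infty$. For large $\nu$ this map is a contraction of $\mathcal B$ into itself. Its fixed point satisfies
$$v_i+e_i=\Theta(e)\ \text{ on } |u_i|=b_i,\qquad w_i+f_i=f_i^{\ge m}\ \text{ on } |u_i|=a_i.\tag{2}$$

*Step 3: gluing.* Define morphisms to $X^{\rm an}$ as follows.

- On $V(b)$, take $s(\Theta(e))$.
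- On $A_{K_i}(a_i,b_i)$, specialise $\Gamma_i$ at $(S,T)=(v_i,w_i)$ and evaluate the resulting rational curve at $\lambda_i$.
- On $D_{K_i}(a_i)$, take $s_i(f_i^{\ge m})$.

By (1) and (2), these morphisms agree on the circles where their domains meet. The domains form a finite affinoid covering of $\mathbb P^{1,\rm an}_K$. So the morphisms glue, and by GAGA we obtain a $K$-morphism $h:\mathbb P^1_K\to X$.

It agrees with $g_i=s_i(0)$ modulo $u_i^m$. Since $\Theta(e)$ and $f_i^{\ge m}$ tend to $0$ as $\nu\to\infty$, it is as close as we wish to $g$ on $V(b)\supset V(\rho'')$, and to $g_i$ on $D_{K_i}(a_i)\supset D_{K_i}(\rho'_i)$. ∎

## §3. Analytic discs and rational curves

In the proofs of Theorems 3.1 and 3.2 we may assume that $|K^\times|$ is countable, so that irrational radii are dense. Indeed, the data in either theorem involve only countably many elements of $K$. We may replace $K$ by the closure of a countable, non-trivially valued subfield containing them. By Lemma 1.1.2 this can be done so as to preserve (T). Note also that (T) is inherited by complete extensions of $K$.

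**Theorem 3.1.** *Assume (T). Two points of $X(K)$ are $R$-equivalent if and only if they lie in $\varphi(D_K(1)(K))$ for some morphism $\varphi:D_K(1)\to X^{\rm an}$.*

*Proof.* By Proposition 1.1.1, two $R$-equivalent points are the values at $0$ and $1$ of a rational curve. This gives one implication.

For the converse, after composing with an affine map it suffices to show that $\varphi(0)$ and $\varphi(1)$ are $R$-equivalent. Since the classes are open, Lemma 1.2.2 allows us to assume that $\varphi$ is defined on $D_K(r_1)$ with $r_1>1$.

Choose an irrational $r$ with $1<r<r_1$. Restricting $\varphi$ to the circle of radius $r$ gives a point of $X(K_r)$. By (T), this point becomes $R$-equivalent to $\varphi(0)$ over a finite tame extension of $K_r$. By Lemma 1.3.1 it does so over some $K'_t$, where $t=r^{1/e}$ and $K'/K$ is finite and tame. Put
$$\psi(z)=\varphi(z^e).$$
Then $\psi$ is defined on a disc of radius greater than $t$, and $\psi(0)=\varphi(0)$, $\psi(1)=\varphi(1)$. Moreover,
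$$\psi(z)\ \text{ and }\ \psi(0)\ \text{ are $R$-equivalent in } X(K'_t).\tag{3}$$
Property (3) persists when $K'$ is enlarged.

We claim that, after enlarging $K'$, we can write $K'=K(\alpha)$ with $K'/K$ Galois of degree $d$, with $\alpha\neq0$, and with
$$|\sigma\alpha-\alpha|\ge\theta|\alpha|\quad(\sigma\ne1),\qquad t\,\theta^{d}>1,$$
for some $\theta<1$. This follows from the proof of Lemma 1.3.2, in which the field $K'$ does not depend on $\theta$. So we may fix $d$ first, and then take $\theta$ close to $1$.

Let $P$ be the minimal polynomial of $\alpha$, and put
$$\chi(z)=\frac{P(0)}{P(z)}\in K(z),\qquad \rho=\frac{|P(0)|}{t\,|P'(\alpha)|}.$$
The radius $\rho$ is irrational. We have $|P(0)|=|\alpha|^d$ and $|P'(\alpha)|\ge(\theta|\alpha|)^{d-1}$, so
$$\rho\le\frac{|\alpha|}{t\,\theta^{d-1}}<\theta|\alpha|.$$
Thus $\rho$ is admissible in the sense of §2, with $\ell=1$ and $\alpha_1=\alpha$. For every admissible $b$ we have
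$$V(b)=\{\,|\chi|\le t\rho/b\,\}.$$

Choose $\rho'<\rho<\rho''$ close to $\rho$, with $\rho''$ admissible and $\rho''\le t\rho$. Then $g=\psi\circ\chi$ is defined on $V(\rho')$, and it has a tube by Lemma 1.2.1. Since $\chi(\infty)=0$ and $\chi(0)=1$, the points $\infty$ and $0$ lie in $V(\rho'')$, and
$$g(\infty)=\varphi(0),\qquad g(0)=\varphi(1).$$

On the circle $|z-\alpha|=\rho$, the function $\chi$ is an element of the field $K'_\rho$ of absolute value $t$. Substituting it for the variable gives a homomorphism of $K'$-algebras $K'_t\to K'_\rho$. Applying this homomorphism to (3), we find that the point of $X(K'_\rho)$ induced by $g$ is $R$-equivalent to the constant point $\psi(0)$.

Proposition 2.2 therefore applies, with $g_1$ the constant morphism $\psi(0)$. It gives $K$-morphisms $h:\mathbb P^1_K\to X$ with $h(\infty)$ arbitrarily close to $\varphi(0)$ and $h(0)$ arbitrarily close to $\varphi(1)$. As $R$-equivalence classes are open, $\varphi(0)$ and $\varphi(1)$ are $R$-equivalent. ∎

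**Theorem 3.2.** *Assume (T). Then conditions (i) and (ii) of Theorem 1 are equivalent.*

*Proof.* Condition (ii) with $m=1$ implies (i). Assume (i), and let $x\in X(K)$ be a point of the common class. Use the coordinate $u_i=z-\alpha_i$ to identify $D_i$ with $D_K(r_i)$.

By Lemma 1.2.2 we may assume that $\varphi_i$ is defined on $D_K(\rho_i'')$, where $\rho_i''>r_i$ and $\rho''$ is admissible. Choose irrational $\rho_i$ with $r_i<\rho_i<\rho_i''$.

Let $L=K_{\rho_i}$, and let $\eta\in L$ be the class of $u_i$. The formula
$$w\mapsto\varphi_i(\eta w)$$
defines an $L$-analytic morphism $D_L(1)\to X_L^{\rm an}$. By Theorem 3.1, *applied over $L$*, its values at $w=1$ and $w=0$ are $R$-equivalent. The first value is the point of $X(K_{\rho_i})$ induced by $\varphi_i$. The second is the image of the centre of $D_i$, which is $R$-equivalent to $x$.

Now apply Proposition 2.2 with $\rho_i'=r_i$, with $g_i=\varphi_i$, and with $g$ the constant morphism $x$. ∎

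**Theorem 3.3.** *Assume (T) and that $K$ is discretely valued. Then the assertions of Theorem 3 hold.*

*Proof.* Let $\pi$ be a uniformiser of $K$. Let $\bar\varphi:\mathbb A^1_k\to\mathcal X_k$ be a morphism, and let $x_0,x_1\in\mathcal X(\mathcal O_K)$ be any lifts of $\bar\varphi(0),\bar\varphi(1)$.

Since $\mathcal X$ is smooth and the source is affine, $\bar\varphi$ lifts successively modulo all powers of $\pi$. At each step the lifts form a torsor under $H^0(\mathbb A^1_k,\bar\varphi^*T_{\mathcal X_k})$. This space surjects onto the sum of the fibres at $0$ and $1$, so the lifts can be chosen to pass through $x_0$ and $x_1$. The generic fibre of the resulting formal morphism is a morphism $\varphi:D_K(1)\to X^{\rm an}$ with $\varphi(0)=x_0$ and $\varphi(1)=x_1$.

By Theorem 3.1, $x_0$ and $x_1$ are $R$-equivalent. Constant morphisms $\bar\varphi$ are allowed, and every point of $\mathcal X_k(k)$ lifts by Hensel's lemma. This proves (ii).

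By Theorem 3.2, $\varphi$ is a uniform limit of rational curves. A morphism sufficiently close to $\varphi$ has the same reduction, as one sees on the coordinates of a finite affine covering of $\mathcal X$. This proves (i).

Finally, a weak Néron model exists and satisfies $\mathcal X(\mathcal O_K)=X(K)$ (cf. [Bosch-Lütkebohmert-Raynaud], Chapter 3). For such a model, (ii) shows that $X(K)\to X(K)/R$ factors through the surjection $X(K)\to\mathcal X_k(k)$. ∎

**Example 3.4.** We show that Theorems 1 and 2 fail without (T). Let $p$ be any prime and $K=\mathbb Q_p$. Let $E$ be the subfield of degree $p$ of the cyclotomic $\mathbb Z_p$-extension of $K$. The smooth variety
$$Y:\quad N_{E/K}(\xi)=1-w^{2p}\ne0$$
is geometrically rational. Let $X$ be a smooth projective compactification of $Y$, and consider the cyclic algebra
$$\mathcal A=\Big(E/K,\ \frac{1-w}{1+w}\Big)\in\operatorname{Br}(Y).$$

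We check that $\mathcal A$ is unramified. Let $v$ be the valuation of a prime divisor of $X$. If $E$ embeds in its residue field, the residue of $\mathcal A$ at $v$ vanishes. Otherwise $v$ is inert in $E(Y)$, so $p$ divides $v(N_{E/K}\xi)=v(1-w^{2p})$. The value of $(1-w)/(1+w)$ is $0$ unless $v(1-w)>0$ or $v(1+w)>0$, and in those cases it is $\pm v(1-w^{2p})$. So the residue vanishes again. By purity, $\mathcal A\in\operatorname{Br}(X)$. Its evaluation is constant on $R$-equivalence classes because $\operatorname{Br}(\mathbb P^1_K)=\operatorname{Br}(K)$.

Since $2p>p/(p-1)$, the binomial series defines a morphism $\varphi:D_K(1)\to Y^{\rm an}$ by
$$w=pz,\qquad \xi=\big(1-(pz)^{2p}\big)^{1/p}.$$
We have $\mathcal A(\varphi(0))=0$. On the other hand, $(1-p)/(1+p)$ is a topological generator of $1+2p\mathbb Z_p$, so by local class field theory it is not a norm from $E$. Hence $\mathcal A(\varphi(1))\neq0$.

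Thus $\varphi(0)$ and $\varphi(1)$ are not $R$-equivalent. Since the classes are open, $\varphi$ is not a uniform limit of rational curves defined over $\mathbb Q_p$.
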